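# Optimal root finding for every concave attachment rule

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tree grows by attaching each new vertex to an old vertex $v$ with probability proportional to $f(\deg v)$. Given the unlabelled tree, how many vertices must be listed to capture the root with probability $1-\varepsilon$? For every positive concave $f$ we determine this number up to a power of $\log(1/\varepsilon)$, by one explicit formula, and we give a linear-time algorithm that attains it. For $f(k)=k^\alpha$ with $0<\alpha<1$, where only polynomial upper bounds were known, the answer is $\exp(c_f\sqrt{\log(1/\varepsilon)})$ with an explicit constant $c_f$. We also obtain the sharp constants for uniform attachment and for diffusion on regular trees, and the sharp exponent for every affine rule.

## 1. Introduction

Brandenberger, Devroye and Goh [4] found the optimal root estimator for size-conditioned critical Galton–Watson trees with a general offspring law. In their setting the success probability is typically of order $1/n$. In growing trees, which come from supercritical branching processes, the root can instead be confined to a set whose size does not depend on $n$ [5]. The basic problem is to find the smallest such size. We solve it, up to logarithmic factors, for a general concave growth rule.

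Let $f:\{1,2,\dots\}\to(0,\infty)$. The tree $T_2$ is an edge $v_1v_2$. To obtain $T_{n+1}$, join $v_{n+1}$ to a vertex $v\in T_n$ chosen with probability proportional to $f(\deg v)$. A *rule* sees $T_n$ with its vertices renamed uniformly at random and outputs a set of vertices. It may be randomised, and it may depend on $f$, $n$ and $\varepsilon$. It *errs* if its output omits $v_1$.

Let $K(\varepsilon)$ be the least $K$ such that, for every $n$, some rule outputs at most $K$ vertices and errs with probability at most $\varepsilon$. Throughout,
$$L=\log(1/\varepsilon).$$

### Previous results

- **Uniform attachment, $f\equiv1$.** Here $\log K=\Theta(\sqrt L)$. The lower bound is due to Bubeck, Devroye and Lugosi [5], and the upper bound to Addario-Berry, Fontaine, Khanfir, Langevin and Têtu [1]. The latter also prove this order for the diffusion on regular trees of Shah and Zaman [12]. The constants were not determined.
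- **Linear attachment, $f(k)=k$.** Here $c/\varepsilon\le K\le\varepsilon^{-1-o(1)}$, by [5] and by Contat, Curien, Lacroix, Lasalle and Rivoirard [6].
- **Affine attachment, $f(k)=k+\delta$ with $\delta>0$.** Banerjee and Bhamidi [2] proved $K\le\varepsilon^{-(2+\delta)/(1+\delta)-o(1)}$.
- **Sublinear attachment, $f(k)=k^\alpha$ with $0<\alpha<1$.** Jog and Loh [9] proved that $K$ is finite. Upper bounds polynomial in $1/\varepsilon$ were obtained in [2] and, for $\alpha>1/2$, by Banerjee and Huang [3]. The polynomial lower bounds in those papers apply only to particular rules.

The models in which the optimal order was known all have a product formula for the likelihood of the root (see Crane and Xu [7]). No such formula is available for general $f$.

### Results

Assume that $f$ is **positive and concave**, so that $\Delta f(k)=f(k+1)-f(k)$ is nonnegative and nonincreasing. Put
$$a=f(1),\qquad b=f(2),\qquad a_j=a+jb,\qquad \gamma=\lim_{k\to\infty} f(k)/k,$$
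$$m(\theta)=\sum_{k\ge1}\prod_{i=1}^k\frac{f(i)}{f(i)+\theta}.$$
The sum $m$ is monotone in $f$, and it equals $a/(\theta-\gamma)$ when $f$ is affine and $\theta>\gamma$. Comparison with affine functions shows that $m$ is finite exactly on $(\gamma,\infty)$, where it decreases from $\infty$ to $0$. Define $\lambda$ by $m(\lambda)=1$, and set
$$\Phi(s)=\sum_{j\ge0}\log^+m(sa_j),\qquad \Lambda(L)=\inf_{s>0}\{sL+\Phi(s)\}.$$

**The algorithm.** Let $B=L^{2+4\lambda/a}$. For a vertex $v$ and an edge $e$ of an $n$-vertex tree $T$, let $n_v(e)$ be the size of the component of $T-e$ that contains $v$, and put
$$x_v(e)=\frac1\lambda\log^+\frac{n}{B\,n_v(e)}.$$
List these numbers in decreasing order as $x_1\ge x_2\ge\cdots$, and define
$$\operatorname{score}(v)=ax_1+b(x_2+x_3+\cdots),\qquad H(T)=\{v:\operatorname{score}(v)\le L+3\}.$$
When $B\ge2$, the edges with $x_v(e)>0$ form a path from $v$ towards the centroid, along which $x_v$ decreases. After rooting $T$ at a centroid, all scores can therefore be computed in $O(n)$ arithmetic operations.

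**Theorem 1.** *Let $f$ be positive and concave. There is a constant $C=C(f)$ such that the following hold for all sufficiently small $\varepsilon$.*

*(a) With probability at least $1-\varepsilon$, simultaneously for all $n$,*
$$v_1\in H(T_n)\qquad\text{and}\qquad |H(T_n)|\le L^Ce^{\Lambda(L)}.$$

*(b) For all $n\ge n_0(f,\varepsilon)$, every rule whose expected output size is at most $L^{-C}e^{\Lambda(L)}$ errs with probability greater than $\varepsilon$.*

*Consequently,*
$$\boxed{\;K(\varepsilon)=\Big(\log\frac1\varepsilon\Big)^{O(1)}\ \inf_{s>0}\ \varepsilon^{-s}\prod_{j\ge0}\max\big\{1,\ m\big(s(f(1)+jf(2))\big)\big\}.\;}$$

The last formula follows from (a) and (b) by discarding the output whenever it is too large. It also holds if the error bound is required only as $n\to\infty$.

Write
$$c_f=2\Big(\frac1b\int_0^\lambda\log m(\theta)\,d\theta\Big)^{1/2}.$$

**Corollary 2.** *Let $f$ be positive and concave, and let $\varepsilon\to0$.*

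1. *If $f(k)=O(k^\alpha)$ for some $\alpha<1$, then $\log K=c_f\sqrt L+O(\log L)$. For uniform attachment, $c_f=2$.*
2. *We have $\log K=O(\sqrt L)$ if and only if $\sum_k f(k)/k^2<\infty$. In that case $\log K\sim c_f\sqrt L$.*
3. *Suppose $f(k)\sim k/(\log k)^\beta$. If $\beta=1$, then $\log K\sim\sqrt{L\log L/b}$. If $0<\beta<1$, then*
$$\log K\sim\Big((1+\beta)\Big(\sum_{j\ge0}a_j^{-1/\beta}\Big)^{\beta}L\Big)^{1/(1+\beta)}.$$
4. *In all cases $K=\varepsilon^{-\gamma/a+o(1)}$, so $K$ is subpolynomial exactly when $f(k)=o(k)$. If $f(k)=k+\delta$ with $\delta>-1$, then $K=\varepsilon^{-1/(1+\delta)}L^{O(1)}$.*

Diffusion on the $d$-regular tree is the model with $f(k)=d-k$ for $1\le k\le d$. This function is decreasing, but the method still applies.

**Theorem 3.** *For diffusion on the $d$-regular tree with $d\ge3$,*
$$\log K(\varepsilon)=2\sqrt{\Big(1-\frac{\log(d-1)}{d-2}\Big)L}+O(\log L).$$

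### The idea

Run the process in continuous time. Suppose that $v$ ends a line of descent with birth times $t_1<\dots<t_k$. The same unlabelled tree arises if this line is created at the very beginning, starting from $v$, and its vertices then stay idle until times $t_1,\dots,t_k$. Idling has probability $e^{-\operatorname{cost}(v)}$, where
$$\operatorname{cost}(v)=b(t_1+\dots+t_{k-1})+at_k=\sum_{i=1}^ka_{k-i}(t_i-t_{i-1}),\qquad t_0=0.\tag{1}$$
This suggests listing the vertices of cost at most $L$, and $e^{\Lambda(L)}$ is essentially the Chernoff bound for their number. The score estimates the cost from subtree sizes.

The score is a truncated and reweighted form of rumour centrality [12]. Unequal weights for the root and its neighbour appear in [6], and a long initial path drives the lower bound of [5]. Our re-rooting inequality (Lemma 8) replaces the missing likelihood formula. Like the argument of [4], it uses the cancellation of a product of degree weights.

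Below, $c$ and $C$ denote positive constants that depend only on $f$ and may change from line to line. We always take $L$ sufficiently large.

## 2. The branching process

We use the standard continuous-time embedding [2, 11]. Start with the edge $v_1v_2$ at time $0$, and let each vertex of degree $k$ give birth at rate $f(k)$. Let $Z(t)$ be the population at time $t$, and let $\tau_n$ be the birth time of $v_n$. The tree at time $\tau_n$ is $T_n$. We regard $v_2$ as a child of $v_1$.

A *family of degree $d$* consists of a founder with initial degree $d$, its future children, and all their descendants. Its size after time $t$ is $Z_d(t)$. It is *fresh* if $d=1$. At a stopping time, the existing vertices found conditionally independent families. For a member of generation $k\ge1$ of a family, define its cost by (1), with times measured from the start of that family.

We use one result about this process.

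**Fact** ([2, Lemma 2.3 and §3.2]). *Suppose that $\inf f>0$, that $f(k)/k$ has a finite limit, and that $1<m(\theta)<\infty$ for some $\theta>0$. Then $e^{-\lambda t}Z_1(t)$ converges almost surely and in $L^2$ to a strictly positive variable $W$, and $\mathbb Ee^{zW}<\infty$ for some $z>0$.*

These hypotheses hold for every positive concave $f$.

Say that a family is *dominated* by a union of families if, under some coupling, its non-founders inject into theirs, preserving generations and parenthood among non-founders and not increasing birth times. Such an injection does not increase costs.

**Lemma 4.** *A family of degree $d$ dominates any family of smaller degree. It is dominated by the union of $R=\lceil b/a\rceil d$ independent fresh families.*

*Proof.* It suffices to couple the founders' birth counts so that they are ordered at all times. We then match the $i$th children and give them identical families, shifted in time. Two birth counts can be coupled in this way if their rates are ordered whenever the counts agree.

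The first claim thus follows from monotonicity of $f$. For the second, the function $j\mapsto f(1+j)-a$ is subadditive. So if $j_1+\dots+j_R=j$, then
$$\sum_rf(1+j_r)\ge(R-1)a+f(1+j)\ge(d-1)(b-a)+f(1+j)\ge f(d+j).\qquad\square$$

Define
$$W^*=\sup_{t\ge0}e^{-\lambda t}Z_1(t),\qquad V_d=\sup_{t\ge0}\big(t-\lambda^{-1}\log Z_d(t)\big).$$
We call $V_d$ the *lag* of the family: it satisfies $Z_d(t)\ge e^{\lambda(t-V_d)}$ for all $t$. For $i\ge2$, let $\rho_i$ be the supremum over $n\ge i$ of the fraction of $T_n$ formed by $v_i$ and its descendants.

**Lemma 5.** *For all $x\ge0$ and $N,i\ge2$:*

*(a) $\mathbb P(W^*>x)\le Ce^{-cx}$.*

*(b) $\mathbb P(V_d>x)\le Ce^{-f(d\wedge2)x}$.*

*(c) With probability at least $1-2e^{-cN}$,*
$$cNe^{\lambda t}\le Z(\tau_N+t)\le CNe^{\lambda t}\quad\text{for all }t\ge0.\tag{2}$$

*(d) $\mathbb P(\rho_i>x/i)\le Ce^{-cx}$.*

*Proof.* (a) Let $(\mathcal F_t)$ be the filtration of a fresh family. By Lemma 4, $\mathbb E[W\mid\mathcal F_t]\ge e^{-\lambda t}Z_1(t)\,\mathbb EW$. Apply Doob's inequality to the submartingale $\exp(z\mathbb E[W\mid\mathcal F_t])$.

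(b) Stop the family when it has $r$ members. While it has $j$ members, its total birth rate is at least $f(d)+(j-1)a$. Each of the $r$ members then founds a family that dominates a fresh one. Hence
$$V_d\le_{\rm st}E_1+\dots+E_{r-1}+\min_{i\le r}V^{(i)},\tag{3}$$
where $E_j$ is exponential with rate $f(d)+(j-1)a$, the $V^{(i)}$ are copies of $V_1$, and all these variables are independent.

Let $p(x)=\mathbb P(V_1>x)$. It tends to zero because $W>0$. Taking $r=2$ in (3) gives
$$p(x)\le e^{-ax/4}+p(3x/4)^2.$$
Choose $x_0$ with $p(x_0)\le\frac14$ and $e^{-ax_0/8}\le\frac14$. Then choose $0<\eta\le a/8$ with $e^{-4\eta x_0/3}\ge\frac12$. The bound $p(x)\le\frac12e^{-\eta x}$ holds on $[x_0,4x_0/3]$, and the recursion extends it to all $x\ge x_0$.

Now let $d\in\{1,2\}$, and take $r\ge2$ with $r\eta>b$. The right side of (3) has the form $E_1+U$, where $U$ is independent of $E_1$ and $\mathbb Ee^{f(d)U}<\infty$. Therefore $\mathbb P(V_d>x)\le e^{-f(d)x}\,\mathbb Ee^{f(d)U}$. The case $d>2$ follows from Lemma 4.

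(c) Condition on the process at time $\tau_N$. The $N$ families have lag at most $x_0$ independently, each with probability at least $3/4$. With probability at least $1-e^{-cN}$, at least half of them do, which gives the lower bound. The founders' degrees sum to less than $2N$, so the families are dominated by at most $CN$ fresh ones. Part (a) and Chernoff's bound give the upper bound.

(d) We may assume $x\le i$. The family of $v_i$ at time $\tau_i$ is fresh. On the event (2) with $N=i$, we have $\rho_i\le W^*/(ci)$, where $W^*$ refers to that family. Apply (a) and (c). $\square$

Next consider a single fresh founder. Let $D_t$ be its degree at age $t$, and let $\sigma_1<\sigma_2<\cdots$ be the birth times of its children. Put
$$\mu(t)=\mathbb Ef(D_t),\qquad X(\theta)=\sum_ie^{-\theta\sigma_i},\qquad J_t=\int_0^t\Delta f(D_u)\,du.$$
The births have mean intensity $\mu$, and
$$m(\theta)=\mathbb EX(\theta)=\int_0^\infty e^{-\theta t}\mu(t)\,dt.$$
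Since $f(k)\le bk$, the process $D_t$ is dominated by a Yule process. It therefore has all moments, which justifies the differentiations below. Write $m_+=\max(m,1)$.

**Lemma 6.** *(a) There is $C_0\ge1$ such that, for all $\theta>\gamma$ and $0\le z\le1/C_0$,*
$$\mathbb E\exp\big(zX(\theta)/m_+(\theta)\big)\le\exp(z+C_0z^2).$$

*(b) The function $\mu$ is nondecreasing and log-concave.*

*(c) $\mathbb E[f(D_t)J_t]\le\mu(t)\,(\log\mu(t)+C)$ for all $t\ge0$.*

*Proof.* Put $\nu=a/b\le1$. Concavity gives $(k-1)\Delta f(k)\le f(k)-a$ and $\nu\Delta f(k)\le a$. Thus
$$\frac{\Delta f(k)}{f(k)}\le\frac1{k-1+\nu}.\tag{4}$$
Equivalently, $f(k)/(k-1+\nu)$ is nonincreasing.

(a) Let $Y=D_t-1+\nu$ and $Y^{(p)}=Y(Y+1)\cdots(Y+p-1)$. The function $M_p(t)=\mathbb EY^{(p)}$ satisfies
$$M_p'=p\,\mathbb E\big[Y^{(p)}f(D_t)/Y\big].$$
As functions of $Y$, the ratio $f(D_t)/Y$ is nonincreasing and $Y^{(p)}/Y$ is nondecreasing. Chebyshev's correlation inequality under the $Y$-biased law gives $M_p'/M_p\le pM_1'/M_1$. Integrating, $M_p\le p!\,(M_1/\nu)^p$.

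Since $X(\theta)=\int_0^\infty\theta e^{-\theta t}(D_t-1)\,dt$, Minkowski's inequality yields
$$\|X(\theta)\|_p\le(p!)^{1/p}\big(1+m(\theta)/\nu\big)\le(p!)^{1/p}\,2m_+(\theta)/\nu.$$
Expand the exponential, using $\mathbb EX\le m_+$ for the linear term. This proves (a) with $C_0=8/\nu^2$.

(b) Monotonicity is clear. Let $p_k(t)=\mathbb P(D_t=k)$. The function $f(k)p_k$ is the density of $\sigma_k$, which is a sum of independent exponentials, so $p_k$ is log-concave. Consequently
$$\frac{p_{k+1}(t)}{p_k(t)}=f(k)\int_0^te^{-f(k+1)u}\,\frac{p_k(t-u)}{p_k(t)}\,du$$
is nondecreasing in $t$. The law $(f(k)p_k(t)/\mu(t))_{k\ge1}$ therefore increases stochastically with $t$. The ratio $\mu'(t)/\mu(t)$ is the mean of the nonincreasing function $\Delta f$ under this law, so it is nonincreasing.

(c) For $u\le t$, the conditional mean $\mathbb E[f(D_t)\mid D_u]$ is nondecreasing in $D_u$, while $\Delta f$ is nonincreasing. The correlation inequality, integrated over $u$, gives $\mathbb E[f(D_t)J_t]\le\mu(t)\,\mathbb EJ_t$. Compensating the jumps of $D$, and then using $z\le\log(1+z)+z^2/2$, (4) and Jensen's inequality, we get
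$$\mathbb EJ_t=\mathbb E\sum_{k<D_t}\frac{\Delta f(k)}{f(k)}\le\mathbb E\log\frac{f(D_t)}a+C\le\log\mu(t)+C.\qquad\square$$

## 3. Counting vertices of small cost

We need to bound the number of vertices of small cost with failure probability far below $\varepsilon$, while losing only a power of $L$. In particular, we cannot afford to lose a constant factor in each generation.

**Lemma 7.** *Let $Q(\ell)$ be the number of non-founders of cost at most $\ell$ in a fresh family. For $\ell\ge1$,*
$$\mathbb P\big(Q(\ell)>C\ell^3e^{\Lambda(\ell)}\big)\le C\ell e^{-2\ell}.$$

*Proof.* Choose $s$ with $s\ell+\Phi(s)\le\Lambda(\ell)+1$. Put $U_0=1$ and
$$U_k=\frac{\sum_{v\text{ in generation }k}e^{-s\operatorname{cost}(v)}}{\prod_{j<k}m_+(sa_j)}.$$
By (1),
$$U_k=\sum_i\omega_iU_{k-1}^{(i)},\qquad \omega_i=\frac{e^{-sa_{k-1}\sigma_i}}{m_+(sa_{k-1})}\le1,$$
where the $U_{k-1}^{(i)}$ are independent copies of $U_{k-1}$, independent of the $\omega_i$.

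We claim that
$$\mathbb Ee^{zU_k}\le\exp(z+4C_0kz^2)\quad\text{whenever }z\ge0\text{ and }4C_0kz\le1.\tag{5}$$
This is trivial for $k=0$. For $k\ge1$, let $z'=z+4C_0(k-1)z^2\le2z$. Condition on the $\omega_i$, and use the induction hypothesis together with $\omega_i^2\le\omega_i$. Lemma 6(a) then gives
$$\mathbb Ee^{zU_k}\le\mathbb E\exp\Big(z'\sum_i\omega_i\Big)\le\exp(z'+4C_0z^2),$$
which is (5). Taking $z=1/(4C_0k)$, we obtain
$$\mathbb P(U_k>8C_0k\ell)\le e^{1-2\ell}.\tag{6}$$

Choose a constant $s_1$ with $m(s_1a)\le1/e$, and let $k_0=\lceil(s_1+2)\ell\rceil$. The expected number of vertices in generation $k_0$ with cost at most $\ell$ is at most
$$e^{s_1\ell}\prod_{j<k_0}m(s_1a_j)\le e^{-2\ell}.$$
Cost increases along lines of descent. So, outside an event of probability $e^{-2\ell}$,
$$Q(\ell)\le e^{s\ell+\Phi(s)}\sum_{1\le k<k_0}U_k.$$
Apply (6) to each term. $\square$

## 4. Proof of Theorem 1(a)

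Let $N=\lceil L^2\rceil$ and $M=\lceil BL^2\rceil$. Let $\mathcal E$ be the event that (2) holds at both $N$ and $M$, and that
$$\rho_i\le C_1(L+\log i)/i\quad\text{for all }i\ge2.\tag{7}$$
For a large enough constant $C_1$, Lemma 5(c,d) gives $\mathbb P(\mathcal E^c)=O(\varepsilon^2)$.

### The root is listed

For $n\le N$ all scores vanish, since $B>N$. Let $n>N$, write $\tau_n=\tau_N+t$, and work on $\mathcal E$.

The edges with $x_{v_1}(e)>0$ form a path $v_1=w_0,w_1,\dots,w_r$. Write $e_j=w_{j-1}w_j$. For $j\ge1$, the subtree of $w_j$ contains more than half of $T_n$. By (7), $\rho_i<1/2$ for all $i>N$, so the whole path lies in $T_N$. In particular, $w_1,\dots,w_{r-1}$ have degree at least $2$ in $T_N$.

For $w\in T_N$, let $d_w$ be its degree in $T_N$, and let $V(w)$ be the lag of the family that it founds at time $\tau_N$. The side of $e_j$ containing $v_1$ includes the family of $w_{j-1}$. Hence
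$$n_{v_1}(e_j)\ge e^{\lambda(t-V(w_{j-1}))},\qquad\text{while}\qquad n\le CNe^{\lambda t}.$$
With $h=\lambda^{-1}\log(B/(CN))$, this gives $x_{v_1}(e_j)\le(V(w_{j-1})-h)_+$. Therefore
$$\operatorname{score}(v_1)\le\sum_{w\in T_N}Y_w,\qquad Y_w=f(d_w\wedge2)\,(V(w)-h)_+.\tag{8}$$
The right side does not depend on $n$.

Given $T_N$, and without conditioning on $\mathcal E$, the $Y_w$ are independent. By Lemma 5(b) and the choice of $B$,
$$\mathbb P(Y_w>y\mid T_N)\le Ce^{-ah}e^{-y}\le CL^{-4}e^{-y}\qquad(y\ge0).$$
For $z=1-1/L$, it follows that $\mathbb E[e^{zY_w}\mid T_N]\le1+CL^{-3}$. Thus
$$\mathbb P\Big(\sum_wY_w>L+3\Big)\le(1+CL^{-3})^Ne^{-z(L+3)}\le\varepsilon/3.\tag{9}$$

### The list is short

Work on $\mathcal E$. Suppose that $v=v_i\in H(T_n)$ for some $n$, where $i>M$. Let $v_j$, with $j\ge2$, be $v$ or one of its ancestors, and let $e(j)$ be the edge from $v_j$ to its parent. By (7),
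$$x_v(e(j))\ge\frac1\lambda\log\frac{j}{C_1B(L+\log j)}.$$
Taking $j=i$ and using $a\,x_v(e(i))\le L+3$ shows that $\log i\le CL$.

For $M<j\le i$, (2) gives $j=Z(\tau_j)\ge cMe^{\lambda(\tau_j-\tau_M)}$. Since $M\ge BL^2$ and $\log j\le CL$, we conclude that
$$x_v(e(j))\ge\tau_j-\tau_M.$$
The score is nondecreasing in each $x_v(e)$. So the cost of $v$, within the family started at time $\tau_M$ to which it belongs, is at most $\operatorname{score}(v)\le L+3$.

By Lemma 4, the families started at $\tau_M$ are dominated by at most $CM$ fresh families. Lemma 7 and a union bound show that, outside a further event of probability $CML\varepsilon^2=o(\varepsilon)$,
$$\Big|\bigcup_nH(T_n)\Big|\le M+CML^3e^{\Lambda(L+3)}.$$
Since $\Phi$ vanishes on $[\lambda/a,\infty)$, the infimum defining $\Lambda$ may be restricted to $s\le\lambda/a$. Hence $\Lambda(L+3)\le\Lambda(L)+3\lambda/a$. Finally, $M$ is bounded by a power of $L$, and the failure probabilities sum to less than $\varepsilon$. $\square$

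**Remark (unknown $f$).** The algorithm depends on $f$ only through $a/\lambda$ and $b/\lambda$. The number of vertices of degree greater than $k$, divided by the number of degree $k$, converges almost surely to $f(k)/\lambda$ [8, 11]. Use these estimates, raise the threshold to $L+4$, and increase the exponent in $B$ by one. Almost surely, for all large $n$, the resulting set contains $H(T_n)$ and is contained in the set defined with threshold $L+5$ and with $BL^2$ in place of $B$. The size argument above applies unchanged to that set. So, as $n\to\infty$, a single algorithm attains the bound for all positive concave $f$.

## 5. Proof of Theorem 1(b)

Fix $n$ and a rule. Let $q(T,v)$ be the probability that the rule omits $v$ when the tree is $T$, averaged over the renaming and over the rule's own randomness. This depends only on the isomorphism class of $(T,v)$. The error probability and the expected output size are
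$$\mathrm{err}=\mathbb E\,q(T_n,v_1),\qquad \bar K=\mathbb E\sum_{v\in T_n}\big(1-q(T_n,v)\big).$$

### Re-rooting

Let $\mathcal G_k$ be generation $k$ of the fresh family founded by $v_2$. For $v\in\mathcal G_k$, write its line of descent as $v_2=u_0,u_1,\dots,u_k=v$, with birth times $0=t_0<\dots<t_k$. Define
$$I(v)=\sum_{j=0}^{k-1}\int_{t_j}^{t_{j+1}}\Delta f(\deg_tu_j)\,dt.$$

**Lemma 8.** *For $k\ge1$, $n\ge k+2$ and $R>0$,*
$$\mathbb E\sum_{v\in\mathcal G_k\cap T_n,\ t_k\le R}q(T_n,v)\,e^{-\operatorname{cost}(v)-I(v)}\le(k+1)\big((a\vee b)R\big)^k\,\mathrm{err}.$$

*Proof.* A *history* from an initial tree $S$ lists the time and parent of each birth until there are $n$ vertices. Put $\Pi(T)=\prod_{u\in T}\prod_{1\le i<\deg u}f(i)$. With respect to counting measure on parents and Lebesgue measure on times, a history with final tree $T$ has density
$$\frac{\Pi(T)}{\Pi(S)}\exp\Big(-\int_0^\tau r(t)\,dt\Big),\tag{10}$$
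where $\tau$ is its last birth time and $r(t)$ is its total birth rate.

Take a history $\omega$ from the edge $v_1v_2$, with a marked vertex $v\in\mathcal G_k\cap T_n$. Form a history $\omega'$ whose initial tree is the path $P=(v_1,u_0,\dots,u_k)$, keeping the time and parent of every birth off $P$. The final tree is unchanged, and $\Pi(P)=a^k$. The map
$$(\omega,v)\mapsto(\omega',t_1,\dots,t_k)$$
is injective. It preserves the reference measures, because for fixed discrete data it only permutes the time coordinates.

There are two differences between the rates in $\omega'$ and $\omega$.

- Before $t_j$, the vertex $u_j$ is already present in $\omega'$. Its rate is $b$ if $1\le j<k$, and $a$ if $j=k$.
- During $[t_j,t_{j+1})$, for $0\le j<k$, the degree of $u_j$ is larger by one in $\omega'$.

These contribute $\operatorname{cost}(v)$ and $I(v)$, respectively, to the integrated rate. The last birth in $\omega'$ is no later than the last birth in $\omega$. By (10), the two densities therefore satisfy
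$$p(\omega)\,e^{-\operatorname{cost}(v)-I(v)}\le a^kp'(\omega').$$
The set $\{0<t_1<\dots<t_k\le R\}$ has volume $R^k/k!$. So the left side of the lemma is at most
$$\frac{(aR)^k}{k!}\,\mathbb E_P\,q(T_n,u_k),$$
where $\mathbb E_P$ refers to growth started from $P$.

In the original model, $T_{k+2}$ is a path with endpoint $v_1$ with probability
$$\pi_k=\prod_{j=2}^{k+1}\frac a{2a+(j-2)b}\ge\frac{(a/(a\vee b))^k}{(k+1)!}.$$
By the Markov property and the isomorphism invariance of $q$, we have $\mathrm{err}\ge\pi_k\,\mathbb E_P\,q(T_n,u_k)$. Combining these bounds proves the lemma. $\square$

### Choice of parameters

The function $\Phi$ is convex, because $\log m$ is convex. On its domain it is locally a finite sum, and it tends to infinity at the left endpoint of that domain. Put $\kappa=4\lambda/(a\wedge b)$, and let $s$ minimise
$$sL+\Phi(s)-\kappa(\log L)\log s.$$
Define
$$k=\#\{j\ge0:sa_j<\lambda\},\qquad \ell=-\Phi'(s+)=-\sum_{j<k}a_j\frac{m'(sa_j)}{m(sa_j)}.$$
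The two one-sided derivatives of $\Phi$ at $s$ differ only if $sa_k=\lambda$, and then they differ by $\lambda|m'(\lambda)|/s$. The conditions for a minimum therefore give
$$\kappa\log L\le s(L-\ell)\le\kappa\log L+C.\tag{11}$$
If $k=0$, then $s\ge\lambda/a$ and $\ell=0$, which contradicts (11) for large $L$. So $k\ge1$ and $s<\lambda/a$. Also $sk(a\wedge b)\le sa_{k-1}<\lambda$, so (11) gives
$$\ell+4k\log L\le L.\tag{12}$$
Since $-\ell$ is a subgradient of $\Phi$ at $s$, we have $\Lambda(\ell)=s\ell+\Phi(s)$. Using (11) once more,
$$\Lambda(\ell)\ge\Lambda(L)-s(L-\ell)\ge\Lambda(L)-C\log L.\tag{13}$$

### Many plausible roots

Let $G_0=\{v\in\mathcal G_k:|\operatorname{cost}(v)-\ell|\le1\}$, and let
$$\Omega=\Big\{y\in(0,\infty)^k:\Big|\sum_{j<k}a_jy_j-\ell\Big|\le1\Big\}.$$
Index the gaps between birth times from the end of the line of descent. By (1) and the branching property,
$$\mathbb E|G_0|=\int_\Omega\prod_{j<k}\mu(y_j)\,dy=e^{\Phi(s)}\,\mathbb E\big[e^{sS};\,|S-\ell|\le1\big].$$
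Here $S=\sum_{j<k}a_j\xi_j$, where the $\xi_j$ are independent with densities $\mu(y)e^{-sa_jy}/m(sa_j)$.

The variable $S$ is nonnegative and has mean $\ell$. Its density is log-concave, by Lemma 6(b) and the closure of log-concavity under convolution. A log-concave variable lies on each side of its mean with probability at least $1/e$ (Grünbaum's inequality; see [10, §5]). By unimodality, one of two cases occurs.

- The density is nondecreasing on $[0,\ell]$. Then $\mathbb P(|S-\ell|\le1)\ge e^{-1}/(\ell+1)$.
- The density is nonincreasing on $[\ell,\infty)$. Since $\mathbb P(S>4\ell)\le\frac14$, we get $\mathbb P(|S-\ell|\le1)\ge(e^{-1}-\frac14)/(3\ell+1)$.

In either case,
$$\mathbb E|G_0|\ge cL^{-1}e^{\Lambda(\ell)}.\tag{14}$$

Next we control $I$. For a single founder and any $g\ge0$, compensation gives
$$\mathbb E\sum_ig(\sigma_i)J_{\sigma_i}=\int_0^\infty g(t)\,\mathbb E[f(D_t)J_t]\,dt.$$
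Apply this to each of the $k$ summands of $I$, and use Lemma 6(c):
$$\mathbb E\sum_{v\in G_0}I(v)\le\int_\Omega\Big(\sum_{j<k}\big(\log\mu(y_j)+C\big)\Big)\prod_{j<k}\mu(y_j)\,dy.$$
Since $\mu$ is nondecreasing, $\mu(y)\le\theta m(\theta)e^{\theta y}$. Use this with $\theta=sa_j<\lambda$. On $\Omega$, the sum in parentheses is then at most
$$\Gamma:=\Lambda(\ell)+Ck\le CL.$$
So $\mathbb E\sum_{v\in G_0}I(v)\le\Gamma\,\mathbb E|G_0|$. Let $G=\{v\in G_0:I(v)\le\Gamma+1\}$. Because $I\ge0$, Markov's inequality and (14) give
$$\mathbb E|G|\ge\frac{\mathbb E|G_0|}{\Gamma+1}\ge cL^{-2}e^{\Lambda(\ell)}.\tag{15}$$

### Conclusion

By (13) and (15), the hypothesis $\bar K\le L^{-C}e^{\Lambda(L)}$ implies $\bar K\le\frac14\mathbb E|G|$ when $C$ is large enough. By monotone convergence, $\mathbb E|G\cap T_n|\ge\frac12\mathbb E|G|$ for all $n\ge n_0$, where $n_0$ does not depend on the rule. For such $n$,
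$$\mathbb E\sum_{v\in G\cap T_n}q(T_n,v)\ge\mathbb E|G\cap T_n|-\bar K\ge\tfrac14\,\mathbb E|G|.$$
Every $v\in G$ has $t_k\le(L+1)/a$ and $\operatorname{cost}(v)+I(v)\le\ell+\Gamma+2$. Lemma 8, (15) and (12) now give
$$\mathrm{err}\ge(CL)^{-k}e^{-\ell-\Gamma-2}\cdot\tfrac14\,\mathbb E|G|\ge cL^{-2}(CL)^{-k}e^{-\ell}>L^{-4k}e^{-\ell}\ge e^{-L}=\varepsilon.\qquad\square$$

## 6. Proof of Corollary 2

By Theorem 1, $\log K=\Lambda(L)+O(\log L)$. It remains to evaluate $\Lambda$.

**Part 4.** The function $\Phi$ is nonnegative, and it is finite exactly on $(\gamma/a,\infty)$. Hence $\Lambda(L)\ge\gamma L/a$ and $\Lambda(L)/L\to\gamma/a$. For $f(k)=k+\delta$ we have $m(\theta)=a/(\theta-1)$. The choice $s=1/a+1/L$ gives $\Lambda(L)\le L/a+\log L+O(1)$.

If $\gamma>0$, both conditions in part 2 fail. So assume from now on that $\gamma=0$. Let $g=\log^+m$ and $A=\int_0^\infty g$. Since $g$ is nonincreasing,
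$$0\le\Phi(s)-\frac1{sb}\int_{sa}^\infty g\le g(sa).\tag{16}$$

We compare $g$ with
$$\psi(\theta)=\sum_{i\ge1}\Big(\frac1i-\frac\theta{f(i)}\Big)_+.$$
We claim that, for each $\eta>0$ and all sufficiently small $\theta$,
$$\psi(\theta)-1\le\log m(\theta)\le(1+\eta)\,\psi\big(\theta/(1+\eta)^2\big)+C_\eta.\tag{17}$$
Write $m=\sum_kP_k$, where $P_k=\prod_{i\le k}(1+\theta/f(i))^{-1}$. For $\theta<a$, concavity shows that the positive terms of $\psi$ are indexed by an initial segment $\{1,\dots,k\}$. Then
$$m\ge kP_k\ge k\exp\Big(-\theta\sum_{i\le k}\frac1{f(i)}\Big)\ge e^{\psi(\theta)-1}.$$
For $\theta\le\eta a$ and every $k$,
$$P_k\le\exp\Big(-\frac\theta{1+\eta}\sum_{i\le k}\frac1{f(i)}\Big)\le k^{-1-\eta}\exp\Big((1+\eta)\,\psi\big(\theta/(1+\eta)^2\big)\Big).$$
Summing over $k$ completes the proof of (17).

**Part 2.** We have $\int_0^\infty\psi=\sum_if(i)/(2i^2)$. By (17), this is finite exactly when $A$ is finite. By (16), $s\Phi(s)\to A/b$ as $s\to0$, whether or not $A$ is finite. Hence $\Lambda(L)/\sqrt L\to2\sqrt{A/b}$.

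**Part 1.** The positive terms of $\psi$ have $i\le C\theta^{-1/(1-\alpha)}$, so $g(\theta)=O(\log(1/\theta))$ as $\theta\to0$. By (16), $\Phi(s)=A/(bs)+O(\log(1/s))$. Minimising gives $\Lambda(L)=2\sqrt{AL/b}+O(\log L)$. For $f\equiv1$ we have $m(\theta)=1/\theta$ and $A=b=1$.

**Part 3.** Comparing the sum with an integral in $u=\log i$ gives
$$\psi(\theta)\sim\int_0^\infty(1-\theta u^\beta)_+\,du=\frac\beta{1+\beta}\,\theta^{-1/\beta}.$$
By (17), $g$ has the same asymptotics. For $\beta<1$, dominated convergence gives
$$\Phi(s)\sim\frac\beta{1+\beta}\,s^{-1/\beta}\sum_{j\ge0}a_j^{-1/\beta}.$$
For $\beta=1$, (16) gives $\Phi(s)\sim\log(1/s)/(2bs)$. Minimising $sL+\Phi(s)$ yields the two stated formulas. $\square$

## 7. Proof of Theorem 3

For $f(k)=d-k$ we have
$$a=d-1,\qquad b=\lambda=d-2,\qquad\mu(t)=ae^{-t},\qquad m(\theta)=\frac a{1+\theta}.$$
We show that Theorem 1 holds, with $B=L^{2+4\lambda}$, by replacing each step that used the monotonicity of $f$.

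**Lower bound.** Lemma 8 and the choice of parameters are unchanged. The function $\mu$ is log-concave, so (14) holds. Now $I(v)\le0$, so $G=G_0$ and (15) is immediate. The conclusion of Section 5 follows as written.

**Growth estimates.** Give a vertex of degree $k$ exactly $d-k$ free *slots*. Each slot fires at rate $1$ and is replaced by a new vertex with $d-1$ slots. Let $F(t)$ count the slots descended from one slot. This is a generalised Yule process, so $e^{-\lambda t}F(t)$ is an $L^2$-bounded martingale with a gamma-distributed limit. By Doob's inequality, its supremum has an exponential tail.

The successive jump rates of $F$ are $1,1+b,1+2b,\dots$. The proof of Lemma 5(b), applied to slots, therefore shows that the lag $V=\sup_t(t-\lambda^{-1}\log F(t))$ satisfies
$$\mathbb P(V>x)\le Ce^{-x}.$$
The tree $T_n$ has $bn+2$ slots, and a fresh family with $j$ members has $bj+1$. Lemma 5(a,c,d) follows by the same proofs, summing over independent slots.

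**Size of the list.** Lemma 6(a) holds because $X(\theta)\le d-1$. Hence Lemma 7 holds. Every family is dominated by one fresh family, so the size bound of Section 4 follows.

**The root is listed.** As in Section 4, the path $e_1,\dots,e_r$ lies in $T_N$. Delete its edges. For $1\le j\le r$, the component of $w_{j-1}$ in $T_N$ has at least $b$ free slots, and at least $a$ when $j=1$. Each such slot $u$ satisfies $n_{v_1}(e_j)\ge F_u(t)/d$. So (8) is replaced by
$$\operatorname{score}(v_1)\le\sum_{u\text{ a slot of }T_N}(V(u)-h)_+,\qquad h=\lambda^{-1}\log\frac{B}{CN}.$$
There are $bN+2$ independent summands, each with tail at most $CL^{-4}e^{-y}$. The calculation (9) applies.

Thus $\log K=\Lambda(L)+O(\log L)$. Here $g=\log^+m$ is bounded, and
$$A=\int_0^{d-2}\log\frac{d-1}{1+\theta}\,d\theta=d-2-\log(d-1).$$
By (16), $\Lambda(L)=2\sqrt{AL/(d-2)}+O(1)$, which proves the theorem. $\square$
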